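\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bu}{{\bf u}}
\newcommand{\bw}{{\bf w}}
\newcommand{\by}{{\bf y}}
\newcommand{\bF}{{\bf F}}
\newcommand{\MM}{\mathbb M}
\newcommand{\OO}{\mathbb O}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{\mathsf d}
\newcommand{\one}{{\bf 1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
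\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\title{An optimal rate derivation of the Poisson-Nernst-Planck-Stokes system from charged Brownian spheres in a viscous solvent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the equations of electrokinetics from a three-dimensional model in which the ions are rigid charged Brownian spheres in a Stokes fluid. The spheres interact through the unmodified Coulomb potential, hard-core exclusion, and the exact many-body mobility matrix, lubrication included. The ions and the solvent are kept fixed, the box is a fixed multiple of the Debye length, and the number $N$ of ions tends to infinity. We prove that the concentrations converge to the solution of the Poisson-Nernst-Planck-Stokes system with Stokes-Einstein diffusivities, for as long as this solution is smooth. The number of species, the valences and the radii are arbitrary. The rate $N^{-1/2}$ is optimal, the bias is $O(N^{-1})$, and the fluctuations are Gaussian. For two species, the convergence holds uniformly in time for all smooth positive data. As a consequence, the Poisson-Nernst-Planck (PNP) system without flow is the dilute limit if and only if its Coulomb force density is a gradient. The proof combines a variational estimate for the mobility, an integration by parts in the position of a single ion, and a truncated $L^p$ estimate for the joint density.

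\bigskip\noindent
{\bf Key words and phrases}: Poisson-Nernst-Planck system, Stokes flow, hydrodynamic interaction, Brownian suspension, mean-field limit, optimal rate convergence

\noindent
{\bf AMS subject classification}: 35Q70, 35Q84, 60K35, 76T20, 76W05, 82C22
\end{abstract}

\section{Introduction}

We consider the Poisson-Nernst-Planck-Stokes (PNPS) system for $M$ ionic species in the periodic box $\Omega=\RR^3/\mathbb Z^3$:
\begin{align}
\partial_tc_s+\nabla\cdot(c_s\bu)&=D_s\nabla\cdot(c_s\nabla\mu_s),\qquad \mu_s=\ln c_s+z_s\phi,\label{pnps1}\\
-\Delta\phi&=\rho:=\textstyle\sum_sz_sc_s,\label{pnps2}\\
-\eta\Delta\bu+\nabla P&=-\rho\nabla\phi,\qquad\nabla\cdot\bu=0.\label{pnps3}
\end{align}
Here $c_s$, $z_s$ and $D_s$ are the concentration, scaled valence and diffusivity of species $s$, and $\eta$ is the viscosity. The potential $\phi$ and the solvent velocity $\bu$ have mean zero. The conserved masses $m_s=\int_\Omega c_s$ satisfy $\sum_sm_s=1$ and $\sum_sz_sm_s=0$. Dropping \eqref{pnps3} and setting $\bu=0$ gives the Poisson-Nernst-Planck (PNP) system. Smooth solutions obey the energy law
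\begin{equation}\label{energy}
\frac{dE}{dt}=-\sum_sD_s\int_\Omega c_s|\nabla\mu_s|^2-\eta\|\nabla\bu\|_2^2,\qquad
E=\sum_s\int_\Omega c_s\ln\frac{c_s}{m_s}+\frac12\|\nabla\phi\|_2^2 .
\end{equation}
In the Energetic Variational Approach \cite{EHL,XSL}, such a law is postulated and the equations are deduced from it.

Liu, Wang, Wise, Yue and Zhou \cite{LWWYZ} used this structure to build a finite difference scheme for the two-species PNP system. They proved positivity, energy stability and convergence at the optimal rate. Their estimate compares a computation with a continuum model. It leaves open the other part of the error, namely the distance between that model and the ions. Which continuum system does a dilute solution of given ions in a given solvent obey, and with what accuracy? We answer this question for the classical description of an electrolyte as a suspension of charged Brownian spheres \cite{EM,RSS}.

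There are two obstacles. The first is the attraction between opposite charges. For repulsive Coulomb forces, mean-field limits follow from the modulated energy of Serfaty \cite{Se} and the modulated free energy of Bresch, Jabin and Wang \cite{BJW}. Optimal rates and Gaussian fluctuations in that case were recently obtained in \cite{WZ,DGR}; see also \cite{DJ}. These arguments use a cancellation that requires all particles to be transported by one velocity field, whereas different ionic species move differently. For charges of both signs, van Meurs, Peletier and Slangen \cite{MPS} proved convergence along subsequences in two dimensions at weak coupling. Carrillo, Guo and Holzinger \cite{CGH} treated three dimensions with the potential mollified at a scale $N^{-\ell}$, for small $\ell$. The physical radius of an ion is of order $N^{-1}$. The PNP system has also been derived from kinetic equations in which the mean-field closure is already made \cite{WLL}.

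The second obstacle is the solvent. With radii of order $N^{-1}$, hydrodynamic interactions are as strong as electrostatic ones. They enter through a mobility matrix that is not a sum of pair terms, degenerates at contact, and also determines the noise. The limits known for sedimenting spheres \cite{Ho,Me,HS} concern deterministic motion and propagate a lower bound on the distance between particles. No comparable bound holds for Brownian spheres. The Brownian result \cite{HLM} concerns rotating particles with fixed centers. We are not aware of an earlier mean-field limit for freely moving Brownian spheres with the exact mobility, or of a particle derivation of \eqref{pnps1}--\eqref{pnps3}.

In this paper we prove the following.
\begin{itemize}
\item[(i)] The ionic system converges to the PNPS system at the rate $N^{-1/2}$, and the relative entropy of all $N$ ions together stays bounded. For two species this holds uniformly in time (Theorem~\ref{thm:main}).
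\item[(ii)] The PNP system is the limit exactly when $\nabla\rho\times\nabla\phi=0$ (Corollary~\ref{cor:pnp}).
\item[(iii)] The bias is $O(N^{-1})$, and the fluctuations have the Gaussian law predicted by fluctuating hydrodynamics \cite{PNBDG}. In particular, the rate in (i) is optimal (Theorem~\ref{thm:clt}).
\end{itemize}

We compare the law of the ions with a local Gibbs state, following Yau \cite{Yau} and \cite{BJW}. Three further steps overcome the obstacles above. First, we compare the true flow with a trial flow in which all crowded ions are held at rest. This is an instance of the hypercircle method \cite{PS}, and it requires no information about lubrication. Second, we replace the missing cancellation by an integration by parts in the position of one ion, based on a Hardy inequality for the potential of the others. Third, dense clusters move too fast to be controlled by entropy. We exclude them by an $L^p$ estimate that is truncated at large values, with a time-dependent exponent as in Gross \cite{Gr}.

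Section~\ref{sec:model} describes the ionic system, and Section~\ref{sec:wp} records its basic properties. The convergence analysis occupies Section~\ref{sec:conv}. Section~\ref{sec:fluct} treats the fluctuations, and Section~\ref{sec:concl} contains concluding remarks.

\section{The ionic system}\label{sec:model}

\subsection{Nondimensionalization}

Take ions of valence $q_s$ and radius $R_s$ in a solvent with viscosity $\eta_0$, Bjerrum length $\ell_B$ and thermal energy $k_B\theta_0$. Place $N$ ions in a periodic cube of side $L_0$, with $m_sN$ of them of species $s$. We assume that the numbers $m_sN$ are integers. The Debye length $\lambda_D$ satisfies $L_0^2/\lambda_D^2=4\pi\ell_BNL_0^{-1}\sum_sq_s^2m_s$. Keeping $L_0/\lambda_D$ fixed therefore means that $L_0=N\ell_*$ for a fixed length $\ell_*$. The number density is $N^{-2}\ell_*^{-3}$, so $N\to\infty$ is simply the dilute limit.

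We measure length, energy and time in the units $L_0$, $k_B\theta_0$ and $L_0^2/D_0$, where $D_0$ is a reference diffusivity. The radii become $\varrho_s/N$ and the viscosity becomes $N\eta$, where
\[
\varrho_s=\frac{R_s}{\ell_*},\qquad \eta=\frac{\eta_0\ell_*D_0}{k_B\theta_0},\qquad z_s=q_s\Big(\frac{4\pi\ell_B}{\ell_*}\Big)^{1/2}.
\]
From now on $\varrho_s>0$, $\eta>0$ and $z_s\in\RR$ are arbitrary fixed numbers. The diffusivities in \eqref{pnps1} are given by the Stokes-Einstein relation
\[
D_s=(6\pi\eta\varrho_s)^{-1}.
\]

The indices $i,j$ label ions. We write $z_j$, $D_j$, $\mu_j$, and so on, for the quantities of the species of ion $j$. Ion $j$ occupies the ball $B_j=B_{r_j}(x_j)$ with $r_j=\varrho_j/N$. We put $\bar\varrho=\max_s\varrho_s$ and $a=\bar\varrho/N$. The configuration space and the energy are
\[
\cD=\{X=(x_j)\in\Omega^N:\ |x_i-x_j|>r_i+r_j\ \text{for } i\ne j\},\qquad
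H(X)=\frac1N\sum_{i<j}z_iz_jG(x_i-x_j).
\]
Here $|x|$ is the periodic distance to $0$, and $G$ is the mean-zero Green function of $-\Delta$.

Constants $C$ may depend on the fixed parameters and on the solution of the PNPS system, but not on $N$ or $t$. Subscripts indicate further dependence. We always take $N$ sufficiently large.

\subsection{The mobility matrix}

Let $\cV$ be the space of divergence-free, mean-zero fields in $H^1(\Omega;\RR^3)$, with
\[
\ip{\bw}{\bw'}=N\eta\int_\Omega\nabla\bw:\nabla\bw',\qquad\tn{\bw}^2=\ip{\bw}{\bw}.
\]
For $X\in\cD$, let $\cV_X$ be the subspace of fields that coincide with a rigid motion in each $B_j$. Let $\cP$ be the orthogonal projection onto $\cV_X$. Forces $\Xi=(\Xi_j)\in\RR^{3N}$ drive the unique flow $\bw\in\cV_X$ with
\[
\ip{\bw}{\bw'}=\sum_j\Xi_j\cdot\bw'(x_j)\qquad\forall\,\bw'\in\cV_X .
\]
This is the weak form of the Stokes problem with no slip, prescribed forces and zero torques. The mobility matrix is defined by $(\MM(X)\Xi)_j=\bw(x_j)$. It is symmetric, positive definite and continuous on $\cD$, and
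\begin{equation}\label{dual}
(\Xi\cdot\MM\Xi)^{1/2}=\sup\Big\{\sum_j\Xi_j\cdot\bw(x_j):\ \bw\in\cV_X,\ \tn{\bw}\le1\Big\}.
\end{equation}

Let $\OO$ be the mean-zero periodic Stokeslet for the viscosity $\eta$. Near the origin it differs from $\OO_0=(8\pi\eta)^{-1}(I/|x|+x\otimes x/|x|^3)$ by a smooth function. Let $\sigma_j$ be the uniform probability measure on $\partial B_{r_j}(0)$, and put $\OO_j=\OO*\sigma_j$. By Stokes' solution for a translating sphere,
\begin{equation}\label{stokes}
\OO_0*\sigma_j=ND_jI\ \text{ in }B_{r_j}(0),\qquad
|\OO_j|\le\frac{C}{|x|+a},\qquad|\nabla\OO_j|\le\frac{C}{(|x|+a)^2}.
\end{equation}
Also $\|\OO_j-\OO\|_1\le a\|\nabla\OO\|_1\le Ca$. The field
\[
\bw_\Xi=\frac1N\sum_j\OO_j(\cdot-x_j)\Xi_j
\]
satisfies $\ip{\bw_\Xi}{\bw'}=\sum_j\Xi_j\cdot\int\bw'(x_j+x)\,d\sigma_j(x)$ for all $\bw'\in\cV$. Hence the flow driven by $\Xi$ is $\cP\bw_\Xi$. The triangle inequality gives
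\begin{equation}\label{Mupper}
\Xi\cdot\MM\Xi=\tn{\cP\bw_\Xi}^2\le\tn{\bw_\Xi}^2\le C\Big(\sum_j|\Xi_j|\Big)^2 .
\end{equation}

We recall the solenoidal cutoff. It is obtained from a smooth cutoff by solving a divergence equation in an annulus \cite[Theorem III.3.1]{Ga}.

\begin{lem}\label{lem:cut}
Let $R<1/4$. There is a linear map $T_{x,R}$ that takes a divergence-free $\bw\in H^1(B_{2R}(x))$ to a divergence-free field in $H^1_0(B_{2R}(x))$, equal to $\bw$ in $B_R(x)$, with
\[
\int|\nabla T_{x,R}\bw|^2+R^{-2}|T_{x,R}\bw|^2\le C\int_{B_{2R}(x)}|\nabla\bw|^2+R^{-2}|\bw|^2 .
\]
Its extension by zero belongs to $\cV$.
\end{lem}

\subsection{The Smoluchowski equation}

The joint probability density $f(t,X)$ of the ions solves
\begin{equation}\label{smol}
\partial_tf=\nabla_X\cdot\big(\MM(\nabla_Xf+f\nabla_XH)\big)\quad\text{in }\cD,
\end{equation}
with no flux through $\partial\cD$. This is the forward equation of Brownian dynamics with hydrodynamic interactions \cite{EM}. Let $\mathcal F$ be the space of $\chi\in L^2(\cD)\cap H^1_{\rm loc}(\cD)$ with $\int_\cD\nabla\chi\cdot\MM\nabla\chi<\infty$. We understand \eqref{smol} as
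\begin{equation}\label{weak}
\int_\cD\chi\,\partial_tf=-\int_\cD(\nabla f+f\nabla H)\cdot\MM\nabla\chi\qquad\forall\,\chi\in\mathcal F .
\end{equation}
The empirical concentrations and potential are
\[
c_s^N=\frac1N\sum_{j\text{ of species }s}\delta_{x_j},\qquad\phi^N=G*\sum_sz_sc_s^N .
\]

\section{Positivity, unique solvability and energy stability}\label{sec:wp}

The two results of this section are standard. We include short proofs of the versions we need.

\begin{thm}\label{thm:micro}
Let $f_0$ be a probability density on $\cD$, bounded above and below by positive constants. Then \eqref{weak} has a unique solution $f\in C([0,\infty);L^2)\cap C^1((0,\infty);\mathcal F)$ with initial value $f_0$. It remains a probability density, it is bounded above and below by positive constants depending on $N$, and $\int_\cD f(\ln f+H)$ is non-increasing.
\end{thm}

\begin{proof}
For fixed $N$, the functions $H$, $\nabla H$ and $\MM$ are bounded on $\cD$, and $\MM$ is locally uniformly positive. So the form $\int\nabla\chi\cdot\MM\nabla\chi\,e^{-H}$ with domain $\mathcal F$ is closed in $L^2(e^{-H}dX)$. It decreases under normal contractions and vanishes on constants. It therefore generates a self-adjoint conservative Markov semigroup \cite[Chapter 1]{FOT}, which we apply to $e^Hf_0$. The last claim follows by testing \eqref{weak} with $\ln f+H$.
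\end{proof}

\begin{thm}\label{thm:macro}
For smooth positive data, the PNPS system has a unique smooth positive solution, which continues as long as $c=(c_s)$ is bounded. If $M=2$, the solution is global and bounded. Every global bounded solution converges exponentially to $(m_s)$ in each $C^k(\Omega)$.
\end{thm}

\begin{proof}
Local existence and uniqueness follow by contraction, and positivity follows from the maximum principle. A bound on $c$ bounds $\nabla\phi$ and $\bu$. Parabolic $L^p$ and Schauder estimates then bound all derivatives of $c$, uniformly in time.

Let $M=2$; see also \cite{CIL}. The case $z_1=z_2=0$ is trivial. Otherwise we may take $z_1>0>z_2$ and put $n_s=|z_s|c_s$. With $s'$ denoting the other species,
\[
\partial_tn_s+(\bu-D_sz_s\nabla\phi)\cdot\nabla n_s-D_s\Delta n_s=-D_s|z_s|n_s(n_s-n_{s'}).
\]
Hence $\max_s\|n_s\|_\infty$ does not increase.

Finally, expanding the square and using the logarithmic Sobolev and Poincar\'e inequalities,
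\[
\sum_s\int c_s|\nabla\mu_s|^2\ge\sum_s\int\frac{|\nabla c_s|^2}{c_s}+2\|\rho\|_2^2\ge\frac EC .
\]
By \eqref{energy}, $E$ decays exponentially. Pinsker's inequality and interpolation finish the proof.
\end{proof}

\section{Optimal rate convergence analysis}\label{sec:conv}

Let $c$ be a smooth positive solution of \eqref{pnps1}--\eqref{pnps3}. We assume that either it is defined on $[0,T]$ with $T<\infty$, or $T=\infty$ and it is bounded. In both cases Theorem~\ref{thm:macro} gives
\begin{equation}\label{reg}
C^{-1}\le c_s\le C,\qquad\|c_s\|_{C^2}\le C,\qquad
\sup_t\kappa+\int_0^T\kappa\,dt\le C,\quad\text{where }\kappa(t)=\max_s\|\nabla\mu_s\|_{C^1}.
\end{equation}
Put
\[
\pi_j=\frac{c_j}{m_j},\qquad\Pi(t,X)=\prod_j\pi_j(t,x_j),\qquad\dd^2=\sum_s\|c_s^N-c_s\|_{H^{-2}}^2 .
\]
Thus $\Pi$ is the law of independent ions. A union bound gives $\Pi(\cD^c)\le CN^2a^3\le C/N$. The initial positions are independent, conditioned on no overlap:
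\begin{equation}\label{init}
f_0=\Pi(0,\cdot)\one_\cD\big/\Pi(0,\cD).
\end{equation}
We write $\EE_g$ for the expectation under a density $g$, and $g(\mathcal A)$ for the integral of $g$ over a set $\mathcal A$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $f$ solve \eqref{weak} and \eqref{init}. For all $t\le T$,
\begin{equation}\label{main1}
\EE_f\big[\dd^2+\|\phi^N-\phi\|_2^2\big]\le\frac CN,\qquad\int_\cD f\ln\frac f\Pi\le C .
\end{equation}
Moreover, there is $q<\infty$ such that, for every $\alpha>0$ and every measurable $Y\ge0$ on $\Omega^N$,
\begin{equation}\label{transfer}
\EE_fY\le C_\alpha\big(\|Y\|_{L^q(\Pi)}+N^{-\alpha}\sup Y\big).
\end{equation}
If $M=2$, these estimates hold with $T=\infty$ for all smooth positive initial concentrations.
\end{thm}

\begin{cor}\label{cor:pnp}
Let $\hat c$ be a smooth positive solution of the PNP system on $[0,T]$, with charge density $\hat\rho$ and potential $\hat\phi$. Start the ions from \eqref{init} with $c(0)=\hat c(0)$. Then $c^N(t)\to\hat c(t)$ in probability in $H^{-2}$ for every $t\in[0,T]$ if and only if $\nabla\hat\rho\times\nabla\hat\phi\equiv0$.
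\end{cor}

\begin{proof}
If the cross product vanishes, then $\hat\rho\nabla\hat\phi$ is curl-free. It has mean zero, so it is a gradient. Thus $\hat c$ solves the PNPS system with $\bu=0$, and Theorem~\ref{thm:main} applies.

Conversely, suppose that $c^N\to\hat c$. By Theorem~\ref{thm:main}, the PNPS solution $c$ equals $\hat c$ while it exists, so it exists on $[0,T]$. Subtracting the two systems gives $\bu\cdot\nabla c_s=0$. Hence $\eta\|\nabla\bu\|_2^2=\int\phi\,\bu\cdot\nabla\rho=0$, and $\rho\nabla\phi=-\nabla P$.
\end{proof}

\begin{rem}
For two species with $z_1=-z_2$, the PNP system is a rescaling of the one in \cite{LWWYZ}. Theorem 5.1 there gives an $\ell^2$ error $O(\Delta t+\Delta x^2)$ for smooth positive solutions, when $\Delta t$ and $\Delta x$ are small and comparable. If the data depend on one coordinate only, that scheme therefore predicts smooth linear observables of the ions with root mean square error $O(\Delta t+\Delta x^2+N^{-1/2})$. If $\nabla\rho\times\nabla\phi\not\equiv0$ initially, an error of order one remains on every grid, however fine.
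\end{rem}

\subsection{Preliminary estimates for independent ions}

The time is fixed in this subsection and the next.

We first measure crowding. Let $\Gamma>0$ be the periodic solution of $-\Delta\Gamma+\lambda^2\Gamma=\delta_0$, and put
\[
\Theta_j(x)=\frac{400\bar\varrho}N\sum_{i\ne j}\Gamma(x-x_i),\qquad\bar\Theta=400\bar\varrho\,\Gamma*\sum_sc_s .
\]
Since $\int\Gamma=\lambda^{-2}$, we can fix $\lambda$ so that $\bar\Theta\le1/4$. We have $e^{-\lambda|x|}/(4\pi|x|)\le\Gamma\le C/|x|$ and $|G|\le C\Gamma$. In particular, for large $N$,
\begin{equation}\label{isolated}
\Theta_j(x)\le3\quad\Longrightarrow\quad|x-x_i|>5a\ \text{ for all }i\neq j .
\end{equation}
We call ion $j$ \emph{good} if $\Theta_j(x_j)\le1$, and \emph{bad} otherwise. Let $N_b$ be the number of bad ions. Then
\begin{equation}\label{suppot}
\frac1N\sum_i\frac1{|x-x_i|+a}\le C(1+N_b)\qquad\forall\,x\in\Omega .
\end{equation}
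Indeed, each term contributes at most $1/\bar\varrho$. If $x_j$ is the good ion nearest to $x$, then $|x_j-x_i|\le2|x-x_i|$ for every other good ion. So these other good ions contribute at most $C\Theta_j(x_j)$ in total.

\begin{lem}\label{lem:conc}
Let $\zeta_i$ be measurable maps from $\Omega$ to a separable Hilbert space $\mathcal X$, with $\|\zeta_i\|\le b$. For $J\subset\{1,\dots,N\}$ put $S_J=N^{-1}\sum_{i\in J}(\zeta_i(x_i)-\EE_\Pi\zeta_i(x_i))$.
\begin{itemize}
\item[(a)] $\EE_\Pi\exp\big(N\|S_J\|^2/(16b^2)\big)\le3$.
\item[(b)] Let $\mathcal X=L^2(\Omega;\RR^d)$, and let $Y_j$ be the value of $S_{\{i:\,i\ne j\}}$ at the point $x_j$. There is $\gamma_b>0$ such that $\EE_\Pi\exp\big(\gamma_b\sum_j\min(|Y_j|^2,1)\big)\le3$.
\item[(c)] $\Pi(N_b\ge4n)\le C_nN^{-n/5}$ for every integer $n\ge1$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Hoeffding's inequality in Hilbert space \cite[Theorem 3.5]{Pi} gives $\Pi(\|S_J\|\ge r)\le2\exp(-Nr^2/(8b^2))$. Integrate this tail.

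(b) We use the usual decoupling by a uniformly random subset $J$, with expectation $\EE_J$. Given $X$ and $j\in J$, the two terms in $Y_j=S_{J^c}(x_j)+S_{J\setminus\{j\}}(x_j)$ have the same law. Hence
\[
\sum_j\min(|Y_j|^2,1)\le8\,\EE_J\sum_{j\in J}\min(|S_{J^c}(x_j)|^2,1).
\]
By Jensen's inequality it suffices to treat a fixed $J$. For $8\gamma\le1$, integrating over the independent variables $x_j$, $j\in J$, bounds the exponential moment by $\EE_\Pi\exp(C\gamma N\|S_{J^c}\|_2^2)$. Now use (a).

(c) Let $\Theta^J=400\bar\varrho N^{-1}\sum_{i\notin J}\Gamma(\cdot-x_i)$ and $N_J=\#\{j\in J:\Theta^J(x_j)>1/2\}$. The same symmetry gives $N_b\le4\EE_JN_J$. By convexity,
\[
\Pi(N_b\ge4n)\le\max_J\EE_\Pi(N_J-n+1)_+\le\max_J\EE_\Pi\binom{N_J}{n}\le\max_J\EE_\Pi\big(CN|\{\Theta^J>1/2\}|\big)^n .
\]
We have $\EE_\Pi\Theta^J\le1/4$ and $\Gamma\in H^{1/4}\subset L^{12/5}$. Therefore $|\{\Theta^J>1/2\}|\le C\|\Theta^J-\EE_\Pi\Theta^J\|_{H^{1/4}}^{12/5}$. Part (a) with $\mathcal X=H^{1/4}$ gives the claim.
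\end{proof}

The modulated energy and the unnormalized local Gibbs state are
\[
\cE=H-\sum_jz_j\phi(x_j)+\frac N2\|\nabla\phi\|_2^2,\qquad Q=\Pi e^{-\cE}\one_\cD .
\]
The first bound below is a signed, hard-core counterpart of the partition function estimates in \cite{WZ,DGR}. Its proof combines Onsager's positivity argument \cite{On} with the decomposition of Fefferman and de la Llave \cite{FL}.

\begin{lem}\label{lem:part}
There is $\tau\in(0,1]$ such that, for all $n$,
\[
\EE_\Pi[\one_\cD e^{-2\cE}]\le C,\qquad\EE_\Pi[\one_\cD\one_{N_b\le n}e^{\tau\cE}]\le C_n,\qquad\EE_\Pi\cE^2\le C .
\]
\end{lem}

\begin{proof}
Put $\nu_j=z_j(\delta_{x_j}-\pi_j)$. For an even kernel $\cK\in L^2(\Omega)$ define
\[
\Delta_j[\cK]=\frac1N\sum_{i<j}\langle\nu_j,\cK*\nu_i\rangle,\qquad\cE[\cK]=\sum_j\Delta_j[\cK].
\]
Since $N\rho=\sum_jz_j\pi_j$, expanding gives $|\cE-\cE[G]|\le C$. Under $\Pi$ the $\Delta_j$ are martingale differences. Their conditional variances satisfy $V_j\le C\|N^{-1}\sum_{i<j}\cK*\nu_i\|_2^2$. As $G\in L^2$, this proves the third bound.

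There is $\epsilon_0>0$ such that
\begin{equation}\label{mart}
\EE_\Pi\exp\Big(\sum_j\min(\Delta_j[\cK],\tfrac12)\Big)\le\sqrt3\qquad\text{if }\|\cK\|_2\le\epsilon_0 .
\end{equation}
Indeed, $e^{\min(y,1)}\le1+y+y^2$ for all real $y$. Hence $\exp\sum_j(\min(2\Delta_j,1)-4V_j)$ has mean at most one. By Jensen's inequality and Lemma~\ref{lem:conc}(a), $\EE_\Pi\exp(4\sum_jV_j)\le\max_j\EE_\Pi e^{4NV_j}\le3$ for small $\epsilon_0$. The Cauchy-Schwarz inequality gives \eqref{mart}.

Next, $|\Delta_j[G]|\le C(1+\Theta_j(x_j))$. Choose $\tau$ so that $\|\tau G\|_2\le\epsilon_0$ and $\Delta_j[\tau G]\le1/2$ for good ions. On $\cD\cap\{N_b\le n\}$, the bad ions contribute at most $C_n$ to $\cE[G]$, by \eqref{suppot}. So \eqref{mart} gives the second bound.

For the first bound we use
\[
\frac1{4\pi|x|}=\int_0^\infty\cK_r(x)\,dr,\qquad\cK_r=\frac{\one_{B_r}*\one_{B_r}}{4\pi^2r^5}.
\]
The kernel $\cK_r$ is nonnegative, positive definite, supported in $|x|\le2r$, and at most $Cr^{-2}$. For $\ell<r_0<1/4$ write $G=G_1+G_2+G_3$, with $G_1=\int_0^\ell\cK_r\,dr$ and $G_2=\int_\ell^{r_0}\cK_r\,dr$. The kernels $G_2$ and $G_3$ are continuous, and their Fourier coefficients at nonzero frequencies are nonnegative. Adding and subtracting the diagonal terms gives
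\[
\cE[G_3]\ge-C_{r_0},\qquad\cE[G_2]\ge-C/\ell .
\]
Since $\|G_2\|_2^2\le r_0$, we can fix $r_0$ so that \eqref{mart} applies to $-4G_2$.

Given $x_j$, the variable $\Delta_j[G_2]$ is a sum of independent centered terms. They are bounded by $C/(N\ell)$ and have total variance at most $C/N$. Bernstein's inequality gives $\Pi(-4\Delta_j[G_2]>1/2)\le e^{-N\ell/C}$. Consequently
\[
\EE_\Pi e^{-4\cE[G_2]}\le\sqrt3+N\exp(C/\ell-N\ell/C).
\]
This is bounded if we take $\ell=C_*N^{-1/2}$ with $C_*$ large and fixed.

It remains to treat $G_1$. Its centering terms are bounded by $CN\|G_1\|_1\le CN\ell^2\le C$. Let $d_j$ be the distance from $x_j$ to the nearest other ion. Ions with $d_j\ge2r$ do not interact through $\cK_r$. Positive definiteness, applied to the remaining ions, gives
\[
\sum_{i\ne j}z_iz_j\cK_r(x_i-x_j)\ge-Cr^{-2}\#\{j:d_j<2r\}.
\]
Integrate in $r$ and use $Nd_j\ge1/C$ on $\cD$. We obtain
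\[
-4\cE[G_1]\le C+\sum_j\vartheta(d_j)\quad\text{on }\cD,\qquad\vartheta(d)=C\min\Big(1,\frac1{Nd}\Big)\one_{d<2\ell}.
\]
Let $d_j^-$ and $d_j^+$ be the distances to the nearest ion of smaller and of larger index. Then $\vartheta(d_j)\le\vartheta(d_j^-)+\vartheta(d_j^+)$. Integrating in the order $x_N,\dots,x_1$, we find
\[
\EE_\Pi\exp\Big(2\sum_j\vartheta(d_j^-)\Big)\le\Big(1+CN\int_\Omega\vartheta(|x|)\,dx\Big)^N\le(1+C\ell^2)^N\le C .
\]
The same holds for $d_j^+$. Two applications of the Cauchy-Schwarz inequality finish the proof.
\end{proof}

In particular,
\begin{equation}\label{QPi}
\int QY\le C\|Y\|_{L^2(\Pi)}\qquad\text{for }Y\ge0 .
\end{equation}

\subsection{Consistency analysis}

Let $F=(F_s)$ be a family of $C^1$ vector fields on $\Omega$. It defines microscopic forces and macroscopic velocities by
\[
\bF=(F_j(x_j))_j\in\RR^{3N},\qquad\bu[F]=\OO*\sum_sc_sF_s,\qquad v_s[F]=D_sF_s+\bu[F].
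\]
Since $\OO$ annihilates gradients, the PNPS system reads
\begin{equation}\label{onsager}
\partial_tc_s=\nabla\cdot(c_sv_s[\nabla\mu]),\qquad\bu=-\bu[\nabla\mu].
\end{equation}
We first compare $\MM\bF$ with the trial velocities
\[
\tilde v_j=v_j[F](x_j)\ \text{ if $j$ is good},\qquad\tilde v_j=0\ \text{ if $j$ is bad}.
\]

\begin{lem}\label{lem:hydro}
Let $\|F\|_{C^1}\le1$. There is a function $\cS=\cS_F$ on $\Omega^N$ with $N\dd^2\le\cS\le CN$ and $\EE_\Pi e^{\gamma\cS}\le C$, where $\gamma>0$ is independent of $N$, $t$ and $F$. For $X\in\cD$, $\Xi\in\RR^{3N}$ and $n\ge1$, the following hold.
\begin{itemize}
\item[(a)] $\sum_{j:\,\Theta_j(x_j)\le3}|\Xi_j|^2\le C\,\Xi\cdot\MM\Xi$.
\item[(b)] If $N_b\le n$, there is $\by\in\cV$ with $\bw_\bF-\by=\tilde v_j$ in $B_j$ for all $j$, and $\tn{\by}^2\le C\cS+C_n$.
\item[(c)] $|\Xi\cdot(\MM\bF-\tilde v)|^2\le(\Xi\cdot\MM\Xi)\big(C\cS+C_n+CN^2\one_{N_b>n}\big)$.
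\end{itemize}
The coefficient of $\cS$ does not depend on $n$.
\end{lem}

\begin{proof}
(a) If $\Theta_j(x_j)\le3$, then $B_{2a}(x_j)$ is disjoint from every other ball $B_{2a}(x_i)$, by \eqref{isolated}. The field $\sum T_{x_j,a}\Xi_j$, summed over these $j$, therefore belongs to $\cV_X$. Its squared norm is at most $CNa\sum|\Xi_j|^2$. Insert it in \eqref{dual}.

(b) Apply Lemma~\ref{lem:conc}(b) to the maps
\[
\zeta_i(x')=\big(\OO_i(\cdot-x')F_i(x'),\ a(|\cdot-x'|+a)^{-2}\big),
\]
which are bounded in $L^2$. With the resulting $Y_j$, put $\cS=N\dd^2+\sum_j\min(|Y_j|^2,1)$. Dirac masses are bounded in $H^{-2}$, so Lemma~\ref{lem:conc}(a),(b) and H\"older's inequality give the stated bounds on $\cS$.

For a good ion $j$, define the divergence-free field
\[
{\bf e}_j=\frac1N\sum_{i\ne j}\OO_i(\cdot-x_i)F_i(x_i)-\bu[F](x_j)+\frac1N\big((\OO-\OO_0)*\sigma_j\big)(\cdot-x_j)F_j(x_j)
\]
in $B_{2a}(x_j)$. By \eqref{stokes}, ${\bf e}_j=\bw_\bF-\tilde v_j$ in $B_j$. Since $\|\OO_i-\OO\|_1\le Ca$, the value ${\bf e}_j(x_j)$ is the first component of $Y_j$ up to $O(1/N)$. By \eqref{stokes} and \eqref{isolated}, $a|\nabla{\bf e}_j|$ is bounded in $B_{2a}(x_j)$ by
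\[
\frac CN+\frac{Ca}N\sum_{i\ne j}(|x_j-x_i|+a)^{-2}\le\frac CN+C|Y_j| .
\]
Moreover $|Y_j|\le C$, because $j$ is good. Lemma~\ref{lem:cut} now gives
\begin{equation}\label{goodcost}
\tn{T_{x_j,a}{\bf e}_j}^2\le C\min(|Y_j|^2,1)+CN^{-2}.
\end{equation}

We turn to the bad ions. Start from their balls $B_a(x_j)$. Whenever the doubles of two balls meet, replace both by one ball that contains them and has at most three times the sum of their radii. After at most $n$ steps, the bad ions are covered by balls $B_{R_l}(y_l)$ with disjoint doubles and $a\le R_l\le C_na$. Put $\by_0=\sum_lT_{y_l,R_l}\bw_\bF$. By \eqref{stokes} and \eqref{suppot}, $|\bw_\bF|+a|\nabla\bw_\bF|\le C_n$ everywhere. Hence
\begin{equation}\label{badcost}
N\int|\nabla\by_0|^2+a^{-2}|\by_0|^2\le C_n .
\end{equation}
Finally set
\[
\by=\by_0+\sum_{j\text{ good}}T_{x_j,a}({\bf e}_j-\by_0).
\]
The terms of the sum have disjoint supports, and each avoids all other ions. So $\by=\bw_\bF$ in a bad ion, and $\by={\bf e}_j$ in a good ion $j$. The energy bound follows from \eqref{goodcost}, \eqref{badcost} and Lemma~\ref{lem:cut}.

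(c) If $N_b\le n$, then $\bw_\bF-\by\in\cV_X$. Thus $\cP\by=\cP\bw_\bF-(\bw_\bF-\by)$, and the value of $\cP\by$ at $x_j$ is $(\MM\bF-\tilde v)_j$. Apply \eqref{dual} and (b). If $N_b>n$, bound $\Xi\cdot\MM\bF$ by \eqref{Mupper} and $\Xi\cdot\tilde v$ by (a).
\end{proof}

Next we fix $j$ and a non-overlapping configuration of all other ions. Write $\pi=\pi_j$, $\Theta=\Theta_j$ and
\[
\psi=z_j\Big(\frac1N\sum_{i\ne j}z_iG(\cdot-x_i)-\phi\Big),\qquad\cG=\{\Theta\le1\},\qquad\cB=\Omega\setminus\cG .
\]
Let $\Omega'$ be the open set of admissible positions of ion $j$. It contains $\{\Theta\le3\}$, on which $|\psi|\le C$. As a function of $x_j\in\Omega'$, the state $Q$ is proportional to $\pi e^{-\psi}$. The next lemma is an approximate integration by parts against this weight. It uses no derivative at positions close to other ions.

\begin{lem}\label{lem:one}
Let $k\in H^1_{\rm loc}(\Omega')$ be bounded above and below by positive constants, with $\int_{\Omega'}\pi e^{-\psi}k=1$. Put
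\[
I=\int_{\Theta<3}\pi e^{-\psi}\frac{|\nabla k|^2}k,\qquad
\beta=\int_{\Omega'\cap\cB}\pi e^{-\psi}k,\qquad w=\|\psi\|_2^2+\|\Theta-\bar\Theta\|_2^2 .
\]
For every $\delta>0$ and $A\in C^1(\Omega;\RR^3)$, the quantity
\[
\mathcal R(A)=\int_\cG e^{-\psi}\nabla k\cdot A+\int_{\Omega'}e^{-\psi}k\,\nabla\cdot A+\int_\Omega\psi\,\nabla\cdot A
\]
satisfies $|\mathcal R(A)|\le\|A\|_{C^1}\big(\delta I+C_\delta(w+\beta)\big)$, with $C_\delta$ independent of $k$ and of the configuration.
\end{lem}

\begin{proof}
Let $\|A\|_{C^1}=1$ and $e=w+\beta$. The direct bound $|\mathcal R|\le C(\sqrt I+1+\sqrt w)$ proves the claim when $w\ge w_0$, for any fixed $w_0>0$. So we assume that $w\le w_0$, with $w_0$ small depending on $\delta$. Note that $|\cB|\le2w$.

\emph{Step 1: a Hardy inequality.} Away from the ions, $\Delta\Theta=\lambda^2\Theta$. Test this with $\chi^2\zeta^2$, where $\zeta=(3-\Theta)_+$ and $\chi\in H^1_{\rm loc}(\Omega')$. This gives
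\[
2\int\zeta\chi^2|\nabla\Theta|^2=2\int\zeta^2\chi\nabla\chi\cdot\nabla\Theta+\lambda^2\int\Theta\zeta^2\chi^2 .
\]
Let $\theta=\min(1,(2-\Theta)_+)$. Since $\zeta\ge1$ on $\{\Theta\le2\}$, Young's inequality yields
\begin{equation}\label{hardy}
\|\chi\nabla\theta\|_2^2\le C\int_{\Theta<3}|\nabla\chi|^2+\chi^2 .
\end{equation}

\emph{Step 2: a Poincar\'e inequality.} We have $\int_{\Theta<3}k\le C$ and $\int_{\Theta<3}|\nabla\sqrt k|^2\le CI$. Put $b=\int\theta\sqrt k\big/\int\theta\le C$ and $\chi=\sqrt k-b$. Then $\int_{1<\Theta<3}\chi^2\le C(\beta+|\cB|)\le Ce$. So \eqref{hardy} gives
\[
\|\chi\nabla\theta\|_2^2\le C(I+e+\|\theta\chi\|_2^2).
\]
The function $\theta\chi$ belongs to $H^1(\Omega)$ and has mean zero, and $\nabla\theta=0$ a.e.\ on $\cG$. By the Sobolev-Poincar\'e and H\"older inequalities,
\[
\|\theta\chi\|_2\le C\|\nabla(\theta\chi)\|_{6/5}\le C\sqrt I+C|\cB|^{1/3}\|\chi\nabla\theta\|_2 .
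\]
For small $w_0$ we conclude that $\|\theta\chi\|_2^2\le C(I+e)$.

To identify $b$, combine the three facts
\[
\int_\cG\pi e^{-\psi}k=1-\beta,\qquad\Big|\int_\cG\pi e^{-\psi}-1\Big|\le C\sqrt w,\qquad\int_\cG|k-b^2|\le C\|\theta\chi\|_2 .
\]
They give $|b-1|\le|b^2-1|\le C\sqrt{I+e}$. Hence $\int_{\Theta<3}(\sqrt k-1)^2\le C(I+e)$. Another use of \eqref{hardy} shows that $y=\theta(\sqrt k-1)$ satisfies
\begin{equation}\label{yH1}
\|y\|_{H^1(\Omega)}^2\le C(I+e).
\end{equation}

\emph{Step 3: integration by parts.} The function $(1+y)^2$ is defined on all of $\Omega$ and equals $k$ on $\cG$. Also $\int_\Omega\nabla\cdot((1+y)^2A)=0$. With $\omega=e^{-\psi}\one_\cG-1$, it follows that
\[
\mathcal R=\int_\Omega\omega\,\nabla\cdot\big((2y+y^2)A\big)+\int_\Omega(\omega+\psi)\nabla\cdot A+\int_{\Omega'\cap\cB}e^{-\psi}k\,\nabla\cdot A .
\]
We have $|\omega|\le C$, $\|\omega\|_2^2\le Cw$ and $\|\omega+\psi\|_1\le Cw$. In particular, $\|\omega\|_3\le Cw^{1/3}$. The embedding $H^1\subset L^6$ and \eqref{yH1} give
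\[
|\mathcal R|\le C\big(\sqrt{w(I+e)}+w^{1/3}(I+e)+e\big).
\]
Choose $Cw_0^{1/3}\le\delta/2$ and apply Young's inequality.
\end{proof}

We now combine the two lemmas. With $v=v[F]$, define
\begin{equation}\label{Lambda}
\Lambda_F=N\sum_s\Big\langle c_s^N-c_s,\ \frac{\nabla\cdot(c_sv_s)}{c_s}+z_s\,G*\sum_{s'}z_{s'}\nabla\cdot(c_{s'}v_{s'})\Big\rangle .
\end{equation}
For a probability density $g=Qk$ on $\cD$, put
\[
\cH(g)=\EE_g\ln k,\qquad\cI(g)=\EE_g[\nabla\ln k\cdot\MM\nabla\ln k].
\]

\begin{prop}\label{prop:key}
Let $g=Qk$ be a probability density, where $k\in\mathcal F$ is bounded above and below by positive constants. For $\delta>0$ and $n\ge1$,
\begin{equation}\label{key}
\big|\EE_g[\nabla\ln k\cdot\MM\bF+\Lambda_F]\big|\le\|F\|_{C^1}\Big(\delta\,\cI(g)+C_\delta\EE_g\cS+C_{\delta,n}\big(1+N^2g(N_b>n)\big)\Big),
\end{equation}
where $\cS$ is associated with $F/\|F\|_{C^1}$. Moreover,
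\begin{equation}\label{entS}
\EE_g\cS\le\frac2\gamma\big(\cH(g)+C\big).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\|F\|_{C^1}=1$. By Lemma~\ref{lem:hydro}(c) and Young's inequality, replacing $\MM\bF$ with $\tilde v$ produces an error of the stated form.

Put $A_j=\pi_jv_j[F]$, so that $\|A_j\|_{C^1}\le C$. Then
\[
\Lambda_F=\sum_j\Big(\frac{\nabla\cdot A_j}{\pi_j}(x_j)+\int_\Omega z_j(\phi^N-\phi)\nabla\cdot A_j\Big),\qquad
z_j(\phi^N-\phi)=\psi_j+\frac{z_j^2}NG(\cdot-x_j),
\]
where $\psi_j$ is the function $\psi$ for ion $j$. In the $j$th term, condition on the other ions. The conditional density of $x_j$ has the form required in Lemma~\ref{lem:one}, and
\[
\EE_g[\nabla\ln k\cdot\tilde v+\Lambda_F]=\sum_j\EE_g\mathcal R_j(A_j)+O(1).
\]
Lemma~\ref{lem:hydro}(a) gives $\sum_j\EE_gI_j\le C\cI(g)$. Next, $\sum_j\EE_g\beta_j=\EE_gN_b\le n+Ng(N_b>n)$. Convolution with $G$ or $\Gamma$ maps $H^{-2}$ to $L^2$, so $w_j\le C(\dd^2+N^{-2})$ and $\sum_jw_j\le C(\cS+1)$. Lemma~\ref{lem:one} now gives \eqref{key}.

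Finally, Jensen's inequality gives $\frac\gamma2\EE_g\cS\le\cH(g)+\ln\int Qe^{\gamma\cS/2}$. The last term is bounded by \eqref{QPi}.
\end{proof}

\subsection{A rough error estimate}

The term $N^2g(N_b>n)$ in \eqref{key} is not controlled by the entropy, so we cannot apply Gronwall's inequality to $\cH(f)$ directly. We first prove \eqref{transfer}.

Put $h=f/Q$ and $\bF^\mu=(\nabla\mu_j(x_j))_j$. The definition of $Q$ and \eqref{onsager} give the exact identities
\begin{equation}\label{ident}
\nabla f+f\nabla H=f(\nabla\ln h+\bF^\mu),\qquad\partial_t\ln Q=\Lambda_{\nabla\mu}.
\end{equation}
By Theorem~\ref{thm:micro}, for $t>0$ the function $h$ lies in $\mathcal F$ and is bounded above and below by positive constants. This justifies the test functions below.

For $1<p\le2$ and $L\ge1$, define
\[
\Psi_p(h)=\begin{cases}h^p,&h\le L,\\L^p+pL^{p-1}(h-L),&h>L,\end{cases}\qquad k=\min(h,L)^p .
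\]
Direct computation shows that
\begin{equation}\label{Psi}
h\Psi_p'-\Psi_p=(p-1)k,\qquad\partial_p\Psi_p\ge\frac{k\ln k}p,\qquad
k\le h\min(h,L)^{p-1}\le\Psi_p\le p\,h\min(h,L)^{p-1}.
\end{equation}
Let $p(t)$ be non-increasing. Put $\mathcal J=\int Q\Psi_{p(t)}(h)$, $Z=\int Qk\le\mathcal J$ and $g=Qk/Z$. Test \eqref{weak} with $\Psi_p'(h)$. We have $h\nabla\Psi_p'(h)=(p-1)\nabla k$, and $\nabla\ln h=p^{-1}\nabla\ln k$ wherever $\nabla k\ne0$. Together with \eqref{ident} and \eqref{Psi}, this gives
\[
\mathcal J'\le-(p-1)Z\Big(\frac1p\cI(g)+\EE_g[\nabla\ln k\cdot\MM\bF^\mu+\Lambda_{\nabla\mu}]\Big)+\frac{p'}p\int Qk\ln k .
\]
Apply Proposition~\ref{prop:key} with $\delta\sup\kappa\le1/2$, and note that
\[
Z\cH(g)=\int Qk\ln k-Z\ln Z\le\int Qk\ln k+1,\qquad Zg(N_b>n)\le L^2Q(N_b>n).
\]
We obtain
\begin{equation}\label{Jineq}
\mathcal J'\le\Big(C_1\kappa(p-1)+\frac{p'}p\Big)\int Qk\ln k+C_n\kappa\big(\mathcal J+1+N^2L^2Q(N_b>n)\big).
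\end{equation}
The constant $C_1$ is independent of $n$ and $L$. This allows us to choose the parameters in the following order.

First, with $\tau$ from Lemma~\ref{lem:part}, define $p$ by
\[
1-\frac1{p(t)}=\frac\tau{1+\tau}\exp\Big(-C_1\int_0^t\kappa\Big).
\]
Then $p(0)=1+\tau$, and the first term on the right of \eqref{Jineq} vanishes. By \eqref{reg}, $p(t)\ge p_*$ for a constant $p_*>1$. Second, given $\alpha$, put $L=N^{\alpha/(p_*-1)}$. Third, use Lemma~\ref{lem:conc}(c) to choose $n=n(\alpha)$ with $N^2L^2\Pi(N_b>n)^{1/2}\le C_\alpha$. By \eqref{QPi}, the inequality \eqref{Jineq} becomes
\[
\mathcal J'\le C_\alpha\kappa(\mathcal J+1).
\]

At $t=0$ we have $h=e^\cE/\Pi(\cD)$. Hence \eqref{Psi} and Lemma~\ref{lem:part} give
\[
\mathcal J(0)\le C\,\EE_\Pi[\one_\cD\one_{N_b\le n}e^{\tau\cE}]+CL\,\Pi(N_b>n)\le C_\alpha .
\]
Gronwall's inequality yields $\mathcal J(t)\le C_\alpha$ for all $t\le T$. By \eqref{Psi},
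\[
f(h>L)\le C_\alpha L^{1-p_*}=C_\alpha N^{-\alpha},\qquad\int_{h\le L}Qh^{p_*}\le\mathcal J+\int Q\le C_\alpha .
\]
H\"older's inequality on $\{h\le L\}$, followed by \eqref{QPi}, proves \eqref{transfer} with $q=2p_*/(p_*-1)$.

\subsection{A refined error estimate}

Apply \eqref{transfer} with $\alpha=2$ to $\cS$ and to $\one_{N_b>n}$. By Lemmas~\ref{lem:hydro} and \ref{lem:conc}(c), we can now fix $n$ so that
\begin{equation}\label{Sbound}
\EE_f\cS\le C,\qquad f(N_b>n)\le CN^{-2}.
\end{equation}
Since $\|\phi^N-\phi\|_2^2\le C\dd^2\le C\cS/N$, this proves the first estimate in \eqref{main1}.

Next test \eqref{weak} with $\ln h$. By \eqref{ident}, \eqref{key} and \eqref{Sbound},
\[
\frac d{dt}\cH(f)=-\cI(f)-\EE_f[\nabla\ln h\cdot\MM\bF^\mu+\Lambda_{\nabla\mu}]\le-\frac12\cI(f)+C\kappa .
\]
Initially, $\cH(f_0)=\EE_{f_0}\cE-\ln\Pi(\cD)\le C$ by Lemma~\ref{lem:part}. That lemma and Jensen's inequality also give $-2\EE_f\cE\le\int f\ln(f/\Pi)+C$. Hence
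\[
\cH(f)=\int f\ln\frac f\Pi+\EE_f\cE\ge\frac12\int f\ln\frac f\Pi-C .
\]
Integrating in time, we arrive at
\begin{equation}\label{refined}
\int_\cD f\ln\frac f\Pi+\int_0^t\cI(f)\,dt'\le C .
\end{equation}
The assertion for $M=2$ follows from Theorem~\ref{thm:macro}. Theorem~\ref{thm:main} is proved. \qed

\section{Bias and fluctuation analysis}\label{sec:fluct}

Let $T<\infty$, and let $\varphi^T=(\varphi_s^T)$ be smooth test functions. Let $\varphi$ solve the backward system
\begin{equation}\label{adjoint}
\partial_t\varphi_s+\bu\cdot\nabla\varphi_s+D_s\Delta\varphi_s-z_s\nabla\phi\cdot v_s+z_s\,G*\sum_{s'}z_{s'}\nabla\cdot(c_{s'}v_{s'})=0,\qquad\varphi(T)=\varphi^T,
\end{equation}
where $v=v[\nabla\varphi]$. This is the adjoint of the linearized PNPS system. It is parabolic with nonlocal terms of lower order, so it has a unique smooth solution. Define
\[
\xi(t)=\sqrt N\sum_s\langle c_s^N-c_s,\varphi_s(t)\rangle,\qquad{\sf m}(F,F')=\sum_s\int_\Omega c_sF_s\cdot v_s[F'] .
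\]
The form ${\sf m}$ is symmetric, and ${\sf m}(F,F)=\sum_sD_s\int c_s|F_s|^2+\eta\|\nabla\bu[F]\|_2^2$. In this section, constants may depend on $\varphi$ and $T$.

\begin{thm}\label{thm:clt}
Under the assumptions of Theorem~\ref{thm:main},
\[
\Big|\EE_f\sum_s\langle c_s^N(T)-c_s(T),\varphi_s^T\rangle\Big|\le\frac CN .
\]
Moreover, $\xi(T)$ converges in law to a centered Gaussian variable with variance
\[
\Sigma^2=\sum_s\Big(\int c_s\varphi_s^2-\frac1{m_s}\Big(\int c_s\varphi_s\Big)^2\Big)\Big|_{t=0}+2\int_0^T{\sf m}(\nabla\varphi,\nabla\varphi)\,dt .
\]
If some $\varphi_s^T$ is not constant, then $\Sigma>0$, so the rate in \eqref{main1} cannot be improved.
\end{thm}

The two parts of ${\sf m}$ represent the thermal noise in the ionic fluxes and in the solvent stress. The proof uses an expansion of the mobility.

\begin{lem}\label{lem:exp}
For families $F$ and $F'$ that are bounded in $C^1$,
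\[
\bF\cdot\MM\bF'=N{\sf m}(F,F')+N\sum_s\big\langle c_s^N-c_s,\ F_s'\cdot v_s[F]+F_s\cdot\bu[F']\big\rangle+\mathcal O,\qquad\EE_f|\mathcal O|\le C .
\]
\end{lem}

\begin{proof}
We have
\[
\bF\cdot\MM\bF'=\ip{\bw_\bF}{\bw_{\bF'}}-\ip{(I-\cP)\bw_\bF}{(I-\cP)\bw_{\bF'}} .
\]
If $N_b\le n$, then $(I-\cP)\bw_\bF=(I-\cP)\by$, with $\by$ from Lemma~\ref{lem:hydro}(b). Otherwise $\tn{\bw_\bF}\le CN$ by \eqref{Mupper}. So the last inner product is bounded in $L^1(f)$, by \eqref{Sbound}.

With $\OO_{ij}=\sigma_i*\OO*\sigma_j$, the first inner product equals
\[
\frac1N\sum_{i,j}F_i(x_i)\cdot\OO_{ij}(x_i-x_j)F_j'(x_j).
\]
By \eqref{stokes}, the diagonal terms sum to $\sum_jD_j(F_j\cdot F_j')(x_j)+O(1)$. In each off-diagonal term, write $\delta_{x_i}=\pi_i+(\delta_{x_i}-\pi_i)$ in both variables. Since $\|\OO_{ij}-\OO\|_1\le Ca$, this yields the stated formula, up to $O(1)$ and a remainder
\[
U=\sum_jU_j,\qquad U_j=\frac1N\sum_{i<j}k_{ij}(x_i,x_j).
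\]
Here $k_{ij}$ is centered in each variable under $\Pi$, and $|k_{ij}|\le C(|x_i-x_j|+a)^{-1}$.

The $U_j$ are martingale differences under $\Pi$, with conditional variances $V_j$. The Burkholder-Rosenthal inequality \cite{Bu} states that, for $q\ge2$,
\[
\EE_\Pi|U|^q\le C_q\Big(\EE_\Pi\Big(\sum_jV_j\Big)^{q/2}+\sum_j\EE_\Pi|U_j|^q\Big).
\]
The first term is bounded by Lemma~\ref{lem:conc}(a), applied in $L^2(\pi_j)$. For the second, note that $|k_{ij}|\le CN$ and $\int k_{ij}^2\,\pi_i\,dx_i\le C$. The same inequality, applied to $U_j$ given $x_j$, yields $\EE_\Pi|U_j|^q\le C_q/N$. Thus $\|U\|_{L^q(\Pi)}\le C_q$. As $|U|\le CN^2$, \eqref{transfer} gives $\EE_f|U|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Take $F=\nabla\varphi$, so that $\nabla_X\xi=N^{-1/2}\bF$. Let $\Phi$ be a smooth real function with $|\Phi'|\le1$ and $\Phi''$ bounded. By \eqref{weak} and \eqref{ident},
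\begin{equation}\label{dPhi}
\frac d{dt}\EE_f\Phi(\xi)=\EE_f\Big[\Phi'(\xi)\big(\partial_t\xi-N^{-1/2}\bF\cdot\MM(\nabla\ln h+\bF^\mu)\big)\Big].
\end{equation}

Let $g$ be the probability density proportional to $(2+\Phi'(\xi))f$. Then $g\le3f$. By Lemma~\ref{lem:exp},
\[
\cI(g)\le C\cI(f)+CN^{-1}\EE_f[\bF\cdot\MM\bF]\le C(1+\cI(f)).
\]
Apply \eqref{key} to $g$ and to $f$, use \eqref{Sbound}, and subtract. This gives
\begin{equation}\label{tilt}
\EE_f\big[\Phi'(\xi)(\nabla\ln h\cdot\MM\bF+\Lambda_F)+N^{-1/2}\Phi''(\xi)\,\bF\cdot\MM\bF\big]=O(1+\cI(f)).
\end{equation}

By \eqref{onsager},
\[
\sqrt N\,\partial_t\xi=N\sum_s\langle c_s^N-c_s,\partial_t\varphi_s\rangle+N{\sf m}(F,\nabla\mu).
\]
We also have $c_s^{-1}\nabla\cdot(c_sv_s)-\nabla\mu_s\cdot v_s=D_s\Delta\varphi_s-z_s\nabla\phi\cdot v_s$. Combine these identities with \eqref{Lambda} and with Lemma~\ref{lem:exp} for $F'=\nabla\mu$. In the expression
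\[
\sqrt N\,\partial_t\xi+\Lambda_F-\bF\cdot\MM\bF^\mu
\]
the constant terms cancel, and the terms linear in $c^N-c$ cancel by \eqref{adjoint}. So this expression is bounded in $L^1(f)$.

Finally, Lemma~\ref{lem:exp} and \eqref{main1} give $N^{-1}\bF\cdot\MM\bF={\sf m}(F,F)+O(N^{-1/2})$ in $L^1(f)$. Substituting \eqref{tilt} into \eqref{dPhi}, we obtain
\[
\frac d{dt}\EE_f\Phi(\xi)={\sf m}(\nabla\varphi,\nabla\varphi)\,\EE_f\Phi''(\xi)+O\big(N^{-1/2}(1+\cI(f))\big).
\]
By \eqref{refined}, the time integral of the error is $O(N^{-1/2})$.

Take first $\Phi(\xi)=\xi$. Since $\EE_\Pi\xi(0)=0$, we have $|\EE_{f_0}\xi(0)|\le C\Pi(\cD^c)^{1/2}\le CN^{-1/2}$. This proves the bias estimate. Next take for $\Phi$ suitable multiples of $\cos r\xi$ and $\sin r\xi$, for $r\in\RR$. We find
\[
\EE_fe^{ir\xi(T)}=\exp\Big(-r^2\int_0^T{\sf m}(\nabla\varphi,\nabla\varphi)\,dt\Big)\,\EE_{f_0}e^{ir\xi(0)}+O(N^{-1/2}).
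\]
The law $f_0$ is within $O(1/N)$ of $\Pi(0,\cdot)$ in total variation, so the classical central limit theorem applies to $\xi(0)$. This gives the Gaussian limit with variance $\Sigma^2$. If some $\varphi_s^T$ is not constant, then ${\sf m}(\nabla\varphi,\nabla\varphi)>0$ near $t=T$, and hence $\Sigma>0$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

The PNPS system, including its Stokes-Einstein diffusivities, has been derived as the dilute limit of charged Brownian spheres in a Stokes fluid. The error is Gaussian of order $N^{-1/2}$, with a bias of order at most $N^{-1}$. For a binary electrolyte, the convergence requires no smallness of the data and is uniform in time. The PNP system is the correct limit precisely when the Coulomb force drives no flow.

The result has several limitations. For three or more species, it holds only while the PNPS solution is smooth, and we have not proved that this is for all time. The model is periodic, and it neglects inertia and any dielectric contrast between ions and solvent. The constants depend on the ratio of the box size to the Debye length. We have also bounded the term of order $N^{-1}$ without identifying it. It is expected to contain the relaxation and electrophoretic corrections of Debye, H\"uckel and Onsager.

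\end{document}
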